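\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbf{H}^5}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PGSp}{\operatorname{PGSp}}
\newcommand{\Nrd}{\operatorname{Nrd}}
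\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\myre}{\operatorname{Re}}

\title{A closed hyperbolic $5$-manifold of volume $91\zeta(3)/4$ and its Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a closed orientable hyperbolic $5$-manifold of volume $91\zeta(3)/4=27.34\ldots$ and prove that its Betti numbers are $1,0,2,2,0,1$.
The explicit closed examples known before have volume of the order of $10^5$, and their second Betti numbers are unknown.
We show that every cohomology class of degree between $1$ and $4$ comes from $\SO_5$, and we count these classes on a definite form of $\SO_5$ by the multiplicity formula.
\end{abstract}

\setcounter{tocdepth}{1}
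\tableofcontents

\section{Introduction}\label{Intr}
In 2004, Ratcliffe and Tschantz \cite{rt} constructed a cusped hyperbolic $5$-manifold of volume $7\zeta(3)/4$.
Small closed examples have been much harder to find.
The smallest compact arithmetic hyperbolic $5$-orbifolds are known \cite{be,ek}, but their isotropy groups are large, and so are the degrees of their manifold covers.
The first explicit closed hyperbolic $5$-manifolds were obtained in 2025 by Chen, who glued $117\,964\,800$ copies of a Coxeter prism with the help of a computer.
\begin{theorem}[{\cite{chen}}]
There exist closed orientable hyperbolic $5$-manifolds with $b_1=0$ and volume less than $250\,000$.
\end{theorem}
Chen points out that not even $b_1$ had been known for any closed hyperbolic $5$-manifold, and leaves the higher Betti numbers of these examples open.
Two problems therefore remain.
Is there a closed hyperbolic $5$-manifold whose volume is comparable with that of the cusped example?
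Can one determine the rational homology of some closed hyperbolic $5$-manifold?
We answer both questions affirmatively.

Our manifolds are not commensurable with those of Chen.
They come from a division algebra of degree $4$ over $\Q$ ramified at $2$, $3$ and $\infty$, and are defined in Section \ref{mfd}.
\begin{theorem}[Theorem \ref{volume}]\label{a1}
There exists a closed orientable arithmetic hyperbolic $5$-manifold $N$ with
\begin{equation*}
\vol(N)=\frac{91}{4}\zeta(3)=27.34\ldots.
\end{equation*}
\end{theorem}
This is exactly $13$ times the volume of the manifold of Ratcliffe and Tschantz.
\begin{theorem}[Theorem \ref{betti}]\label{a2}
The Betti numbers of $N$ are $1,0,2,2,0,1$.
It has a double cover $M$ with Betti numbers $1,0,4,4,0,1$.
\end{theorem}
To our knowledge, these are the first closed hyperbolic manifolds of dimension at least $5$ all of whose Betti numbers have been determined.

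A related question asks for hyperbolic rational homology spheres of dimension greater than $3$ (see \cite{em}).
We do not settle it.
What we obtain in this direction is an orbifold.
\begin{theorem}[Theorem \ref{orb}]\label{a3}
The quotient of $M$ by a certain isometry of order $5$ has the rational homology of the $5$-sphere.
\end{theorem}

The difficulty in Theorem \ref{a2} is that $\SO(5,1)$ has no discrete series, so that the Euler characteristic carries no information.
By the Jacquet--Langlands correspondence, we must find all automorphic representations $\pi$ of $\GL_4$ over $\Q$ with certain local components, including those which are not self-dual.
We apply the explicit formula to the Rankin--Selberg square of the exterior square $\wedge^2\pi$, and deduce that $\pi$ is symplectic.
The multiplicity formula then allows us to replace the real group by the compact group $\SO(5)$, where the problem becomes a short computation with the root lattice $A_5$.
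No computer calculation is needed.

Automorphic forms were applied to Betti numbers of hyperbolic manifolds by Calegari--Dunfield \cite{cd} and Bergeron--Clozel \cite{bc}, among others.
The use of explicit formulae to exclude cusp forms goes back to Mestre \cite{me} and Fermigier \cite{fe}.
Its Rankin--Selberg form is due to Miller \cite{mi} and was developed in \cite{cl,che}.
The positivity argument is that of Odlyzko and Poitou \cite{po}.\\

The plan of the paper is the following.
Section \ref{mfd} defines the manifolds, and Section \ref{mainthm} states the main theorems.
Section \ref{MF} collects the multiplicity formulae and liftings that we quote.
Section \ref{EF} derives a numerical inequality from the explicit formula.
The theorems are proved in Section \ref{pf}.

\subsection*{Convention \& Notation}
Let $\A$ and $\A_f$ be the adeles and the finite adeles of $\Q$.
Hyperbolic $5$-space $\Hy$ has curvature $-1$.
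Cuspidal representations are unitary.
The letter $\chi$ always denotes the quadratic Dirichlet character of conductor $3$.
It is odd, and it is the only nontrivial Dirichlet character which is unramified outside $\{2,3\}$ and tame at $2$ and $3$.

We identify irreducible representations of $\GL_n(\Q_v)$ with their Langlands parameters.
At a prime $p$ these are representations of $W_{\Q_p}\times\SL_2(\C)$, and $S_d$ is the irreducible $d$-dimensional representation of $\SL_2(\C)$.
A parameter is tame if it is trivial on wild inertia.
We write $\iota$ for the unramified character of order $2$.
For $a\in\frac12\Z_{\geq0}$, let $\calD_a$ be the representation of $W_\R$ induced from the character $(z/|z|)^{2a}$ of $\C^\times$.
Its $L$-factor is $\Gamma_\C(s+a)$, and
\begin{equation*}
\calD_0=\one\oplus\sgn,\qquad \det\calD_a=\sgn^{2a+1},\qquad \calD_a\otimes\calD_b=\calD_{a+b}\oplus\calD_{|a-b|}.
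\end{equation*}
Irreducible representations of the symmetric group $\frakS_6$ are labelled by partitions, with $[6]$ trivial.

\section{Hyperbolic manifolds attached to a division algebra}\label{mfd}
\subsection{The division algebra}
Let $D$ be the central division algebra over $\Q$ with invariants $\frac14,\frac14,\frac12$ at $2,3,\infty$, and $0$ elsewhere.
It has degree $4$.
The algebras $D_2$ and $D_3$ are division algebras, and $D_\infty=\operatorname{M}_2(\mathbb{H})$, where $\mathbb{H}$ is the algebra of Hamilton quaternions.
Put $G=\operatorname{PGL}_1(D)$.
This group is anisotropic over $\Q$, and
\begin{equation*}
G(\R)=\SL_2(\mathbb{H})/\{\pm1\}=\operatorname{Isom}^+(\Hy).
\end{equation*}

Fix a maximal order $\calO$ of $D$, and let $\calO^1$ be its group of elements of reduced norm $1$.
For $p=2,3$, the order $\calO_p$ is a local ring with residue field $\F_{p^4}$.
We write $x\mapsto\bar x$ for the reduction map.
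For a unit $x$, the reduction of $\Nrd(x)$ is the norm of $\bar x$ to $\F_p$.
Choose a uniformizer $\varpi$ of $D_2$ with $\varpi^4=2$.

\subsection{The level subgroups}
Put
\begin{equation*}
U_2=\{x\in\calO_2^\times\mid \bar x=1\},\qquad
U_3=\{x\in\calO_3^\times\mid \bar x^{10}=1\},\qquad
U_p=\calO_p^\times\quad(p\geq5).
\end{equation*}
Each $U_p$ contains $\Z_p^\times$, and $U_p$ is normal in $D_p^\times$ for $p=2,3$.
\begin{definition}
Let $K_M$ be the image of $\prod_pU_p$ in $G(\A_f)$.
Let $K_N$ be the group generated by $K_M$ and the image of $\varpi^2\in D_2^\times$.
Let $K_Y$ be the group generated by $K_M$ and the image of $\{x\in\calO_2^\times\mid\bar x^5=1\}$.
For $*\in\{M,N,Y\}$ put $\Gamma_*=G(\Q)\cap K_*$, and define
\begin{equation*}
M=\Gamma_M\backslash\Hy,\qquad N=\Gamma_N\backslash\Hy,\qquad Y=\Gamma_Y\backslash\Hy.
\end{equation*}
\end{definition}
These are closed orientable hyperbolic orbifolds.
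The group $K_M$ is normal of index $2$ in $K_N$ and of index $5$ in $K_Y$.
\begin{lemma}\label{comp}
The space $X_*=G(\Q)\backslash(\Hy\times G(\A_f)/K_*)$ is the disjoint union of two copies of $\Gamma_*\backslash\Hy$.
Moreover $[\Gamma_N:\Gamma_M]=2$ and $[\Gamma_Y:\Gamma_M]=5$.
\end{lemma}
\begin{proof}
We have $\Nrd(D^\times)=\Q_{>0}$, $\Nrd(U_3)=1+3\Z_3$, and $\Nrd(U_p)=\Z_p^\times$ for $p\neq3$.
By strong approximation, the reduced norm identifies $G(\Q)\backslash G(\A_f)/K_M$ with
\begin{equation*}
\A_f^\times\big/\Q_{>0}\,(\A_f^\times)^4\textstyle\prod_p\Nrd(U_p)\cong(\Z/3\Z)^\times.
\end{equation*}
The groups $K_N$ and $K_Y$ have trivial image here, since $\Nrd(\varpi^2)=4\equiv1\bmod 3$.
Hence each $X_*$ has two components.
It also follows that $K_*\subset G(\Q)K_M$, so $\Gamma_*/\Gamma_M\cong K_*/K_M$.
A unit of $\calO_3$ with reduced norm $-1$ normalizes $K_*$ and exchanges the two components.
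\end{proof}

\section{Main theorems}\label{mainthm}
With these definitions, our results read as follows.
\begin{theorem}\label{volume}
The groups $\Gamma_M$ and $\Gamma_N$ are torsion-free.
The closed orientable hyperbolic manifolds $M$ and $N$ satisfy
\begin{equation*}
\vol(M)=\frac{91}{2}\zeta(3),\qquad \vol(N)=\frac{91}{4}\zeta(3).
\end{equation*}
\end{theorem}
\begin{theorem}\label{betti}
The Betti numbers $(b_0,\ldots,b_5)$ are $(1,0,4,4,0,1)$ for $M$, and $(1,0,2,2,0,1)$ for $N$.
\end{theorem}
\begin{theorem}\label{orb}
The orbifold $Y=M/(\Z/5\Z)$ has Betti numbers $(1,0,0,0,0,1)$.
\end{theorem}
The orbifold $Y$ is singular.
Indeed, $2$ and $3$ are inert in the field of fifth roots of unity, so this field embeds in $D$.
All maximal orders of $D$ are conjugate, and hence $\calO^1$ has an element of order $5$.
Its image lies in $\Gamma_Y$.

Every closed hyperbolic $5$-manifold has a parallelizable finite cover \cite{chen}.
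For our manifolds it is necessary to pass to a cover.
\begin{corollary}
Neither $M$ nor $N$ carries two vector fields which are linearly independent at every point.
\end{corollary}
\begin{proof}
By a theorem of Atiyah \cite{at}, two such fields on a closed oriented $5$-manifold force $b_0+b_2+b_4$ to be even.
This sum is $5$ for $M$ and $3$ for $N$.
\end{proof}

\section{Multiplicity formulae and liftings}\label{MF}
This section contains only known results.
\subsection{The Jacquet--Langlands correspondence}
Let $\mathfrak g$ be the Lie algebra of $G(\R)$, and $K_\infty\cong\SO(5)$ a maximal compact subgroup.
Matsushima's formula \cite[Chapter VII]{bw} gives
\begin{equation}\label{mats}
H^i(X_*,\C)=\bigoplus_{\pi'}m(\pi')\,H^i(\mathfrak g,K_\infty;\pi'_\infty)\otimes(\pi'_f)^{K_*},
\end{equation}
where $\pi'$ runs over the automorphic representations of $G(\A)$ and $m(\pi')$ is the multiplicity.
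Only those $\pi'$ contribute for which $\pi'_\infty$ has infinitesimal character $(\frac32,\frac12,-\frac12,-\frac32)$.
The one-dimensional $\pi'$ account exactly for $H^0$ and $H^5$.
\begin{theorem}[{\cite{br}}]\label{jl}
We have $m(\pi')=1$.
There is an injection $\pi'\mapsto\pi$ into the discrete automorphic representations of $\GL_4(\A)$ with trivial central character, compatible with the local Jacquet--Langlands correspondences.
Its image contains every cuspidal $\pi$ with trivial central character such that $\pi_2$ and $\pi_3$ are square-integrable and $\pi_\infty=\calD_{3/2}\oplus\calD_{1/2}$.
\end{theorem}
We use the local compatibility in the following form.
\begin{itemize}
\item For $p\geq5$ we have $\pi_p=\pi'_p$.
\item For $p=2,3$, the representation $\pi_p$ has the same supercuspidal support as the square-integrable representation $\phi_p$ of $\GL_4(\Q_p)$ which corresponds to $\pi'_p$. In particular $\pi_p=\phi_p$ if $\pi_p$ is generic.
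\item The infinitesimal characters of $\pi_\infty$ and $\pi'_\infty$ agree. If $\pi_\infty=\calD_{3/2}\oplus\calD_{1/2}$, then $\pi'_\infty$ is the tempered cohomological representation. Its cohomology has dimension $1$ in degrees $2$ and $3$, and vanishes in the other degrees \cite[Chapter VI, \S4]{bw}.
\end{itemize}

Let $p\in\{2,3\}$, and suppose that $\pi'_p$ is trivial on the units $x$ with $\bar x=1$.
Then its restriction to $\F_{p^4}^\times$ is the sum of a Galois orbit of characters $\theta,\theta^p,\ldots,\theta^{p^{f-1}}$.
It has dimension $f$, and a uniformizer permutes the $f$ eigenlines cyclically.
By \cite{sz,bh},
\begin{equation}\label{tame}
\phi_p=\sigma\boxtimes S_{4/f},
\end{equation}
where $\sigma$ is an irreducible tame representation of $W_{\Q_p}$ of dimension $f$.
Inertia acts on $\sigma$ through the same orbit of characters.

\subsection{The exterior square}
\begin{theorem}[{\cite{kim,he}}]\label{ext}
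Let $\pi$ be a cuspidal representation of $\GL_4(\A)$.
There is an isobaric sum $\wedge^2\pi=\Pi_1\boxplus\cdots\boxplus\Pi_r$ of cuspidal representations whose parameter at every place $v$ is $\wedge^2\pi_v$.
\end{theorem}
If some $\Pi_i$ is the trivial character, then the partial exterior square $L$-function of $\pi$ has a pole at $s=1$.
In other words, $\pi$ is symplectic.

\subsection{The multiplicity formula for a definite form of $\SO_5$}
Let
\begin{equation*}
L=\{x\in\Z^6\mid x_1+\cdots+x_6=0\}
\end{equation*}
be the root lattice $A_5$, with quadratic form $\frac12(x,x)$, and put $H=\SO(L)$.
The group $H(\R)$ is compact.
Since $\det L=6$, the group $H$ is reductive over $\Z[1/3]$, and $H(\Q_p)\cong\PGSp_4(\Q_p)$ for $p\neq3$.
The group $H(\Q_3)$ is the non-split form.
A quadratic character $\mu$ of $\Q_p^\times$ is regarded as a character of $H(\Q_p)$ through the spinor norm, and $\St$ denotes the Steinberg representation.

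The next theorem is due to Arthur \cite{art} for the split group and to Ishimoto \cite{ishi} for its inner forms; see also \cite{rw}.
\begin{theorem}\label{amf}
\begin{enumerate}
\item Let $\tau$ be an automorphic representation of $H(\A)$. There is a formal sum $\bigoplus_i\sigma_i\boxtimes S_{d_i}$, with $\sigma_i$ cuspidal on $\GL_{n_i}(\A)$ and $\sum_in_id_i=4$, which gives the Satake parameters of $\tau$ at its unramified places. We call it the parameter of $\tau$. If it is a cuspidal representation of $\GL_4(\A)$, then it is symplectic.
\item Let $\pi$ be a symplectic cuspidal representation of $\GL_4(\A)$. Then every $\pi_v$ is a symplectic parameter. The automorphic representations of $H(\A)$ with parameter $\pi$ are exactly the restricted tensor products $\bigotimes_v\tau_v$ with $\tau_v$ in the packet of $\pi_v$. Each has multiplicity one.
\end{enumerate}
\end{theorem}
There is no sign condition in the second assertion, because the global component group of $\pi$ is the center of the dual group.
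Like all results based on \cite{art}, Theorem \ref{amf} rests on the stabilization of the twisted trace formula.
We use it only in Subsection \ref{so5}.
It is not needed for Theorem \ref{volume} or for the vanishing of $b_1$.

The local packets are disjoint.
By \cite{cg}, they are the packets constructed in \cite{gt,gtan}.
We need the following cases, in each of which the packet has one element.
\begin{itemize}
\item[(a)] For $H(\R)$, the parameter $\calD_{3/2}\oplus\calD_{1/2}$ corresponds to the trivial representation.
\item[(b)] For $H(\Q_p)$ and $\mu^2=1$, the parameter $\mu\boxtimes S_4$ corresponds to $\St\otimes\mu$.
\item[(c)] For $H(\Q_2)$, a symplectic parameter $\sigma\boxtimes S_2$ with $\sigma$ irreducible and tame corresponds to a subrepresentation of a representation induced from the Klingen parabolic subgroup. The inducing representation is supercuspidal of depth zero.
\item[(d)] The representation $[2,2,1,1]$ of $H(\F_2)\cong\frakS_6$ is cuspidal of dimension $9$. Its compact induction from $H(\Z_2)$ is an irreducible supercuspidal representation $\rho$ of $H(\Q_2)$. The parameter of $\rho$ is the unique irreducible tame symplectic representation of $W_{\Q_2}$ of dimension $4$. Inertia acts on it by characters of order $5$. See \cite{lu}, and \cite{rsy} for the field $\Q_2$, where $\rho$ is called $\mathrm{sc}(16)$.
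\end{itemize}

\section{An inequality for Rankin--Selberg $L$-functions}\label{EF}
We apply the explicit formula with the single test function
\begin{equation*}
F(x)=\cosh(x/2)^{-3}.
\end{equation*}

\subsection{The local terms}
For a parameter $V$ of $W_\R$, let $J(V)$ be the archimedean term of the explicit formula (see \cite{me} and \cite[\S9.3]{cl}).
It is additive in $V$, and
\begin{align*}
J(\calD_a)&=2\log2\pi+2\int_0^\infty\left(\frac{F(x)e^{-(a+\frac12)x}}{1-e^{-x}}-\frac{e^{-x}}{x}\right)dx,\\
J(\one)-J(\sgn)&=\int_0^\infty\frac{F(x)}{\cosh(x/2)}\,dx=\frac43.
\end{align*}
We have $F(x)e^{-x/2}/(1-e^{-x})=(1-\tanh^2(x/2))/\sinh x$.
Gauss's integral for $\Gamma'/\Gamma$ and the substitution $t=e^{-x}$ therefore give
\begin{equation*}
J_a:=J(\calD_a)=2\log\pi-2\frac{\Gamma'}{\Gamma}\Bigl(\frac{a+1}{2}\Bigr)-4\int_0^1\frac{t^a(1-t)}{(1+t)^3}\,dt.
\end{equation*}
Put $\kappa=2\log\pi+2\gamma=3.44389\ldots$, where $\gamma$ is Euler's constant.
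Then
\begin{align*}
J_0&=\kappa-1+4\log2=5.2164\ldots, & J_1&=\kappa-3+4\log2=3.2164\ldots,\\
J_2&=\kappa+7-12\log2=2.1261\ldots, & J_3&=\kappa-27+36\log2=1.3971\ldots,\\
J_4&=\kappa+39-60\log2=0.8550\ldots, & J(\one)&=\tfrac12J_0+\tfrac23=3.2749\ldots.
\end{align*}
We shall need the following values.
\begin{equation}\label{table}
\begin{array}{l|l|r}
V & J(V\otimes V^\vee) & \text{lower bound}\\ \hline
\one\oplus\one & 4J(\one) & 13.09\\
\one\oplus\calD_1 & J(\one)+J_0+2J_1+J_2 & 17.05\\
\one\oplus\one\oplus\calD_1 & 4J(\one)+J_0+4J_1+J_2 & 33.30\\
\one\oplus\one\oplus\calD_2 & 4J(\one)+J_0+4J_2+J_4 & 27.67\\
\one\oplus\one\oplus\calD_1\oplus\calD_2 & 4J(\one)+2J_0+6J_1+5J_2+2J_3+J_4 & 57.11\\
\calD_{3/2}\oplus\calD_{1/2} & 2J_0+3J_1+2J_2+J_3 & 25.73
\end{array}
\end{equation}

Next let $V$ be a unitary generic parameter at a prime $p$.
Let $a(V)$ be the conductor exponent of $V\otimes V^\vee$, and define $t_m(V)$ by
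\begin{equation*}
\log L(s,V\otimes V^\vee)=\sum_{m\geq1}\frac{t_m(V)}{m}p^{-ms}.
\end{equation*}
All $t_m(V)$ are nonnegative \cite{hr}.
To compute them, recall that an irreducible summand $\sigma\boxtimes S_d$ of $V\otimes V^\vee$ contributes $\sigma(p)^mp^{-m(d-1)/2}$ if $\sigma$ is an unramified character, and $0$ otherwise.
If $V$ is tame of dimension $n$, then
\begin{equation}\label{cond}
a(V)=n^2-z(V)\leq n^2-n,
\end{equation}
where $z(V)$ is the dimension of the algebra of endomorphisms of $V$ which commute with inertia and with the monodromy operator.
We put
\begin{equation*}
C_p(V)=a(V)\log p-\sum_{m\geq1}w(p^m)\,t_m(V),\qquad
w(p^m)=\frac{2\log p}{p^{m/2}}F(m\log p)=\frac{16\,p^m\log p}{(1+p^m)^3}.
\end{equation*}
Note that
\begin{equation}\label{w}
w(2)>0.8215,\quad w(4)>0.3548,\quad w(16)>0.0361,\quad w(3)>0.8239,\quad w(9)>0.1581.
\end{equation}

\subsection{The inequality}
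\begin{proposition}\label{ineq}
Let $\Pi$ be an isobaric sum of $r$ pairwise non-isomorphic cuspidal representations whose central characters have finite order.
Suppose that $\Pi$ is unramified at all $p\geq5$.
Then
\begin{equation*}
J(\Pi_\infty\otimes\Pi_\infty^\vee)\leq 8r+C_2(\Pi_2)+C_3(\Pi_3),
\end{equation*}
where $\Pi_2$ and $\Pi_3$ are the local components at $2$ and $3$.
\end{proposition}
\begin{proof}
The completed $L$-function of $\Pi\times\Pi^\vee$ has poles of order $r$ at $0$ and $1$, and no other poles.
Its zeros $s_0$ lie in the strip $0\leq\myre s\leq1$.
Put $\Phi(s)=\int_\R F(x)e^{(s-1/2)x}dx$.
The explicit formula \cite{me,che} states that
\begin{equation*}
\sum_{s_0}\myre\Phi(s_0)=r\bigl(\Phi(0)+\Phi(1)\bigr)-J(\Pi_\infty\otimes\Pi_\infty^\vee)+\sum_pC_p(\Pi_p).
\end{equation*}
At the boundary points $s=it$ and $s=1+it$ of the strip, we have
\begin{equation*}
\myre\Phi(s)=\int_\R\frac{\cos tx}{\cosh^2(x/2)}\,dx=\frac{4\pi t}{\sinh\pi t}>0.
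\end{equation*}
Since $\Phi$ is holomorphic and bounded on the strip, $\myre\Phi\geq0$ throughout it.
Finally $\Phi(0)=\Phi(1)=4$, and $C_p(\Pi_p)\leq0$ for $p\geq5$.
\end{proof}

\section{Proofs of the theorems}\label{pf}
\subsection{Torsion and volume}
We first prove Theorem \ref{volume}.

After multiplication by a rational number, an element of $\Gamma_M$ is represented by some $x\in D^\times$ which lies in every $U_p$.
Its reduced norm is a positive unit of $\Z$.
Hence $\Gamma_M=\Delta/\{\pm1\}$, where $\Delta=\calO^1\cap U_2\cap U_3$.

A root of unity in $D$ has degree at most $4$ over $\Q$.
If $\Gamma_M$ had torsion, then $\Delta$ would therefore contain an element of order $3$, $5$ or $4$.
The first two orders are impossible, because $U_2$ is a pro-$2$ group.
The last is impossible, because $U_3$ is an extension of $\Z/10\Z$ by a pro-$3$ group.
Thus $\Gamma_M$ is torsion-free.

A nontrivial element of finite order in $\Gamma_N$ must then have order $2$ and lie outside $\Gamma_M$.
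It is represented by a non-central $x\in D^\times$ with $x\in\varpi^2U_2$ and $x\in U_p$ for $p\neq2$.
Since $x^2$ is rational, we get $x^2=\pm2$.
If $x^2=2$, then the reduction of $x$ at $3$ has order $4$, contrary to $x\in U_3$.
If $x^2=-2$, then $x$ is central, because $-2$ is a square in $\Q_3$ and $D_3$ is a division algebra.
Thus $\Gamma_N$ is torsion-free.

Normalize the Haar measure on $\SL_2(\mathbb H)$ so that the compact form $\operatorname{SU}(4)$ has volume $1$.
By Prasad's formula \cite{pr}, the covolume of $\calO^1$ is
\begin{equation*}
\prod_{j=1}^3\frac{j!\,\zeta(j+1)}{(2\pi)^{j+1}}\cdot\prod_{p=2,3}(p-1)(p^2-1)(p^3-1)=\frac{\zeta(3)}{23040\,\pi^3}\cdot21\cdot416.
\end{equation*}
To obtain the hyperbolic volume, we multiply by the volume $\pi^3$ of the unit $5$-sphere and by the order $2$ of the center, which acts trivially on $\Hy$.
This gives $\vol(\calO^1\backslash\Hy)=91\zeta(3)/120$.

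By strong approximation, $\calO^1$ surjects onto the product of the norm-one subgroups of $\F_{16}^\times$ and $\F_{81}^\times$.
These have orders $15$ and $40$, so $[\calO^1:\Delta]=15\cdot4=60$.
Since $-1\in\Delta$, we obtain $\vol(M)=91\zeta(3)/2$.
Lemma \ref{comp} gives $\vol(N)=91\zeta(3)/4$.
\qed

\subsection{The parameters associated to cohomology classes}
Let $\mathcal P$ be the set of representations $\pi$ of $\GL_4(\A)$ which correspond, under Theorem \ref{jl}, to the infinite-dimensional $\pi'$ that contribute to \eqref{mats} for $X_M$.
Our goal is to determine $\mathcal P$.
This set is stable under twisting by $\chi$, since $\chi\circ\Nrd$ is trivial on $G(\R)K_M$.

Let $\pi\in\mathcal P$.
It is unramified at all $p\geq5$.
For $p=2,3$, the representation $\pi'_p$ is trivial on the normal subgroup $U_p$, so \eqref{tame} applies.
We write $e_p$ for the order of the character $\theta$.
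The possibilities are
\begin{equation*}
\begin{array}{c|cccc|cccc}
p&2&2&2&2&3&3&3&3\\ \hline
e_p&1&3&5&15&1&2&4&8\\
f&1&2&4&4&1&1&2&2
\end{array}
\end{equation*}

\begin{lemma}\label{cusp}
Every $\pi\in\mathcal P$ is cuspidal, and satisfies $\pi_\infty=\calD_{3/2}\oplus\calD_{1/2}$ and $\pi_p=\phi_p$ for $p=2,3$.
\end{lemma}
\begin{proof}
Suppose that $\pi$ is not cuspidal.
It is not a character, so by the theorem of M{\oe}glin and Waldspurger it is the irreducible quotient of $g|\cdot|^{1/2}\times g|\cdot|^{-1/2}$, where $g$ is a cuspidal representation of $\GL_2(\A)$.
The infinitesimal character of $g_\infty$ is $(1,-1)$, and unitarity gives $g_\infty=\calD_1$.

Let $p\in\{2,3\}$, and compare the supercuspidal support of $\pi_p$ with that of \eqref{tame}.
Clearly $f\neq4$.
If $f=1$, then $g_p$ has exponents $\pm1$, contrary to unitarity.
Hence $f=2$ and $g_p=\sigma$ is a tame supercuspidal representation, of conductor $p^2$.
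Thus $g$ comes from a newform of weight $3$ and level $36$.
Its character is odd and tame, so it is $\chi$.

The formula of Cohen and Oesterl\'e \cite{co} gives the following dimensions for the spaces of cusp forms of weight $3$ and character $\chi$.
\begin{equation*}
\begin{array}{c|cccccc}
\text{level}&3&6&9&12&18&36\\ \hline
\text{dimension}&0&0&0&1&2&6
\end{array}
\end{equation*}
The oldforms of level $36$ span a space of dimension $2\cdot1+2\cdot2=6$.
There is therefore no newform of level $36$, a contradiction.

So $\pi$ is cuspidal, and its local components are unitary and generic.
This gives $\pi_p=\phi_p$ for $p=2,3$.
The parameter $\pi_\infty$ is a sum of irreducible unitary representations twisted by characters $|\cdot|^s$ with $-\frac12<s<\frac12$.
The only such sum with infinitesimal character $(\pm\frac32,\pm\frac12)$ is $\calD_{3/2}\oplus\calD_{1/2}$.
\end{proof}

\subsection{The exterior squares of the parameters}
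Let $\pi\in\mathcal P$.
By Lemma \ref{cusp},
\begin{equation}\label{arch}
\wedge^2\pi_\infty=\one\oplus\one\oplus\calD_1\oplus\calD_2.
\end{equation}
We next decompose $\wedge^2\pi_p$ for $p=2,3$.
For $f=1$ we use $\wedge^2S_4=S_1\oplus S_5$.
For $f=2$ we write $\sigma=\Ind\xi$, where $\xi$ is a character of the unramified quadratic extension, and put $\mu=\xi|_{\Q_p^\times}$.
Then
\begin{equation*}
\wedge^2(\sigma\boxtimes S_2)=\operatorname{Sym}^2\sigma\oplus(\det\sigma\boxtimes S_3)=\Ind\xi^2\oplus\mu\oplus(\mu\iota\boxtimes S_3).
\end{equation*}
Here inertia acts by $\theta^2,\theta^{2p}$ on $\Ind\xi^2$, and by $\theta^{1+p}$ on $\mu$.
For $f=4$ we have $p=2$, and inertia acts on $\wedge^2\pi_2$ by $\theta^3,\theta^6,\theta^{12},\theta^9$ and $\theta^5,\theta^{10}$.

The result is the following table.
In it, $\mu,\mu',\nu$ are unitary characters, and $R_n$ is an irreducible tame representation of $W_{\Q_p}$ of dimension $n$.
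The last column comes from \eqref{cond}.
\begin{equation}\label{loc}
\begin{array}{c|c|l|l|c}
p&e_p&\wedge^2\pi_p& &a(\wedge^2\pi_p)\\ \hline
2&1&\mu\oplus(\mu\boxtimes S_5)&\mu\text{ unramified}&28\\
2&3&R_2\oplus\mu\oplus(\mu\iota\boxtimes S_3)&\mu\text{ unramified}&28\\
2&5&R_4\oplus\mu\oplus\mu'&\mu,\mu'\text{ unramified}&28\\
2&15&R_4\oplus R_2& &30\\ \hline
3&1,2&\mu\oplus(\mu\boxtimes S_5)&\mu\text{ unramified}&28\\
3&4&\nu\oplus\nu\iota\oplus\mu\oplus(\mu\iota\boxtimes S_3)&\nu\text{ ramified; }\nu^2,\mu\text{ unramified}&26\\
3&8&R_2\oplus\mu\oplus(\mu\iota\boxtimes S_3)&\mu\text{ ramified}&28
\end{array}
\end{equation}

\begin{lemma}\label{cost}
Let $V_2$ and $V_3$ be direct summands of $\wedge^2\pi_2$ and $\wedge^2\pi_3$ of the same dimension $n$.
Then
\begin{equation*}
C_2(V_2)+C_3(V_3)<
\begin{cases}
3.59,&n=2,\\
8.60,&n=3,\\
19.31,&n=4,\\
48.54,&n=6.
\end{cases}
\end{equation*}
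\end{lemma}
\begin{proof}
We use \eqref{cond}, \eqref{w}, \eqref{loc} and the nonnegativity of the $t_m$.

If $n=2$, the sum is at most $2\log6<3.59$.

If $n=3$, then $f=2$ at both primes, and $V_p$ is either $\mu\iota\boxtimes S_3$ or $\Ind\xi^2\oplus\mu$.
In the first case $t_m=1+p^{-m}+p^{-2m}$.
In the second case $t_1=1$ and $t_2\geq3$.
Hence the sum is at most
\begin{equation*}
6\log6-w(2)-w(4)-w(3)-w(9)<8.60.
\end{equation*}

If $n=4$, then $C_2(V_2)\leq12\log2<8.32$, and $V_3$ is the sum of $\mu\iota\boxtimes S_3$ and a character.
If that character is $\mu$, then $a(V_3)=10$ and $C_3(V_3)\leq10\log3<10.99$.
Otherwise it is $\nu$ or $\nu\iota$.
Then $a(V_3)=12$, $t_1=\frac{22}{9}$ and $t_2>2$, so that
\begin{equation*}
C_3(V_3)\leq12\log3-\tfrac{22}{9}w(3)-2w(9)<10.99.
\end{equation*}

Finally let $n=6$.
If $e_2\neq15$, then $C_2(V_2)\leq28\log2<19.87$.
If $e_2=15$, then $t_2=2$ and $t_4=6$, so that
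\begin{equation*}
C_2(V_2)\leq30\log2-2w(4)-6w(16)<19.87.
\end{equation*}
If $e_3=4$, then $C_3(V_3)\leq26\log3<28.67$.
If $e_3\leq2$, then $t_1=1+\frac29+\sum_{j=0}^43^{-j}>2.7$, and $C_3(V_3)\leq28\log3-2.7\,w(3)<28.67$.
If $e_3=8$, then
\begin{equation*}
t_m=\bigl(1+(-1)^m\bigr)+1+2(-3)^{-m}+(1+3^{-m}+9^{-m}).
\end{equation*}
Thus $t_1=\frac{16}{9}$ and $t_2>4$, so that
\begin{equation*}
C_3(V_3)\leq28\log3-\tfrac{16}{9}w(3)-4w(9)<28.67.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{symp}
For every $\pi\in\mathcal P$, the trivial character is a constituent of $\wedge^2\pi$.
In particular $\pi$ is symplectic.
\end{lemma}
\begin{proof}
By Theorem \ref{ext}, the cuspidal constituents of $\wedge^2\pi$ are unramified at $p\geq5$ and tame at $2$ and $3$.
Their real components add up to \eqref{arch}, so their central characters have finite order.
A constituent of degree $1$ is an even tame Dirichlet character unramified outside $\{2,3\}$, and is therefore trivial.

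Suppose that there is no constituent of degree $1$.
If the two copies of $\one$ in \eqref{arch} belong to different constituents, then one of these has real component $\one\oplus\calD_1$.
Otherwise some constituent has real component
\begin{equation*}
\one\oplus\one,\qquad \one\oplus\one\oplus\calD_1,\qquad \one\oplus\one\oplus\calD_2\qquad\text{or}\qquad\one\oplus\one\oplus\calD_1\oplus\calD_2.
\end{equation*}
We apply Proposition \ref{ineq} to this constituent, with $r=1$.
By \eqref{table} and Lemma \ref{cost}, the five cases give, in order,
\begin{gather*}
17.05<8+8.60,\qquad 13.09<8+3.59,\qquad 33.30<8+19.31,\\
27.67<8+19.31,\qquad 57.11<8+48.54.
\end{gather*}
Each of these inequalities is false.
\end{proof}

\begin{lemma}\label{stein}
Let $\pi\in\mathcal P$.
After replacing $\pi$ by $\pi\otimes\chi$ if necessary, we have $\pi_3=\mu\boxtimes S_4$ with $\mu\in\{1,\iota\}$.
\end{lemma}
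\begin{proof}
By Lemma \ref{symp}, $\wedge^2\pi_3$ contains the trivial representation.
Hence $e_3\neq8$ by \eqref{loc}.

Suppose that $e_3=4$ and $\pi\not\cong\pi\otimes\chi$.
Put $\Pi=\pi\boxplus(\pi\otimes\chi)$.
On inertia at $3$ we have $\chi=\theta^2$, so twisting by $\chi$ exchanges $\theta$ and $\theta^3$.
At $2$ the character $\chi$ is unramified.
Thus, at both primes, $\pi$ and $\pi\otimes\chi$ have the same inertial action and the same monodromy.
As $a(\pi_p)=12$, we get $a(\Pi_p)=48$ for $p=2,3$.
Moreover $\Pi_\infty=\pi_\infty\oplus\pi_\infty$.
Proposition \ref{ineq} with $r=2$ and \eqref{table} give
\begin{equation*}
102.92=4\cdot25.73\leq16+48\log6<102.01,
\end{equation*}
a contradiction.

Suppose that $e_3=4$ and $\pi\cong\pi\otimes\chi$.
By \cite{ac}, the base change of $\pi$ to $E=\Q(\sqrt{-3})$ is $g\boxplus g^c$, where $g$ is a cuspidal representation of $\GL_2$ over $E$ and $g^c$ is its conjugate.
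Let $\omega$ be the central character of $g$.
Then $\omega_\infty(z)=(z/|z|)^{2k}$ with $k\in\{\pm1,\pm2\}$.
The base change of $\wedge^2\pi$ is $\omega\boxplus\omega^c\boxplus(g\boxtimes g^c)$, where the last term is automorphic by \cite{ra}.
Hence $\omega$ occurs in the base change of some cuspidal constituent $\Sigma$ of $\wedge^2\pi$.
Since $k\neq0$, this constituent has degree $2$, and $\Sigma_\infty=\calD_{|k|}$.

The central character of $\Sigma$ is odd, so it equals $\chi$ and is ramified at $3$.
On the other hand, the summand $\mu$ in the row $e_3=4$ of \eqref{loc} belongs to the trivial constituent of $\wedge^2\pi$.
So the component of $\Sigma$ at $3$ is $\nu\oplus\nu\iota$, whose determinant is unramified.
This is again a contradiction.

Therefore $e_3\leq2$.
After twisting by $\chi$ if necessary, $\pi_3=\mu\boxtimes S_4$ with $\mu$ unramified.
Since $\wedge^2\pi_3$ contains the trivial representation, $\mu^2=1$.
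\end{proof}

\subsection{The automorphic representations of the definite form of $\SO_5$}\label{so5}
Let $K(2)$ be the kernel of $H(\Z_2)\to H(\F_2)$.
Let $\mathcal T$ be the set of automorphic representations $\tau$ of $H(\A)$ such that
\begin{itemize}
\item $\tau_\infty$ is trivial, and $\tau_p$ is unramified for $p\geq5$;
\item $\tau_3=\St\otimes\mu$ with $\mu\in\{1,\iota\}$;
\item $\tau_2^{K(2)}\neq0$.
\end{itemize}
\begin{lemma}\label{tree}
The set $\mathcal T$ has exactly one element $\tau$.
It satisfies $\tau_2\cong\rho$.
\end{lemma}
\begin{proof}
Put $\Lambda=H(\Z[1/3])$ and $\Lambda_0=H(\Z)=\{\sgn(h)h\mid h\in\frakS_6\}\cong\frakS_6$.
The group $\Lambda_0$ acts faithfully on $L/2L$, and $H(\F_2)$ has order $720$.
Hence reduction modulo $2$ is an isomorphism $\Lambda_0\cong H(\F_2)$.

The genus of $L$ has one class.
Indeed, by gluing, every lattice in it is the orthogonal complement of a primitive sublattice $A_1\oplus A_2$ of $E_8$, and these sublattices are conjugate under the Weyl group.
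As the rank is odd, there is also only one proper class.
Therefore
\begin{equation}\label{quot}
H(\Q)\big\backslash H(\A)\big/H(\R)K(2)\textstyle\prod_{p\geq5}H(\Z_p)=\Lambda\backslash\bigl(H(\Q_3)\times H(\F_2)\bigr).
\end{equation}

The building of $H(\Q_3)$ is a tree.
Its vertices are the $\Z_3$-lattices $P$ with $3P^\vee\subset P\subset P^\vee$, and its edges are the proper inclusions.
The dimension of $P^\vee/P$ over $\F_3$ is $1$ or $3$.
In the first case, the edges at $P$ correspond to the ten isotropic lines of $P/3P^\vee$.
In the second case, they correspond to the four isotropic lines of $P^\vee/P$.

The lattice $P_0=L\otimes\Z_3$ is a vertex of the first kind.
Its ten isotropic lines are spanned by the permutations of $u=(1,1,1,-1,-1,-1)$.
They correspond to the partitions of six letters into two triples.
Let $\epsilon_0$ be the edge given by $u$.
Its stabilizer in $\Lambda$ is $B=\frakS_3\wr\frakS_2\subset\Lambda_0$.
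Since the class number is one, $\Lambda$ is transitive on the vertices of the first kind, and hence on the edges.

The other end of $\epsilon_0$ is $P_1=L'\otimes\Z_3$, where
\begin{equation*}
L'=\{x\in L\mid(x,u)\equiv0\bmod3\}=A_2\perp A_2\perp\Z u
\end{equation*}
has index $3$ in $L$.
For $j=1,2$, let $r_j$ act as $-1$ on the $j$-th copy of $A_2$ and trivially on its orthogonal complement.
The group $R=\langle r_1,r_2\rangle\subset\Lambda$ has order $4$, fixes $P_1$, and has trivial image in $H(\F_2)$.
The last property shows that $R\cap\Lambda_0=1$.
So $R$ permutes the four edges at $P_1$ simply transitively.

The spinor norm of $r_j$ is $\det A_2=3$.
If $h\in\frakS_6$ is a transposition, then $-h$ acts as $-1$ on the orthogonal complement of a root, and its spinor norm is $6/2=3$.
Thus
\begin{equation}\label{sign}
\iota(r_1)=\iota(r_2)=-1,\qquad \iota|_{\Lambda_0}=\sgn.
\end{equation}

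Let $\mathcal A$ be the space of smooth functions on \eqref{quot}, and put $W_\mu=\Hom_{H(\Q_3)}(\St\otimes\mu,\mathcal A)$.
As a representation of $H(\F_2)$, the space $W_1\oplus W_\iota$ is the sum of the spaces $\tau_2^{K(2)}$ for $\tau\in\mathcal T$, counted with multiplicity.

The Steinberg representation is the first compactly supported cohomology group of the tree \cite{bs}.
By Frobenius reciprocity, $W_\mu$ is the space of functions $c(\epsilon,x)$ of an edge $\epsilon$ and an element $x\in H(\F_2)$ such that
\begin{equation*}
c(\lambda\epsilon,\lambda x)=\mu(\lambda)c(\epsilon,x)\quad(\lambda\in\Lambda),\qquad
\sum_{\epsilon\ni P}c(\epsilon,x)=0\quad\text{for every vertex }P.
\end{equation*}
The map $c\mapsto c(\epsilon_0,\cdot)$ identifies the functions satisfying the first condition with
\begin{equation*}
\Ind_B^{\frakS_6}\mu=\mu\otimes\bigl([6]\oplus[4,2]\bigr).
\end{equation*}
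It suffices to impose the second condition at $P_0$ and $P_1$.
At $P_0$ it removes the summand $\mu\otimes[6]$.
At $P_1$ it reads
\begin{equation*}
\Bigl(\sum_{r\in R}\mu(r)\Bigr)c(\epsilon_0,x)=0.
\end{equation*}
By \eqref{sign}, the sum is $4$ if $\mu=1$, and $0$ if $\mu=\iota$.
We conclude that
\begin{equation*}
W_1=0,\qquad W_\iota=\sgn\otimes[4,2]=[2,2,1,1].
\end{equation*}
Since $W_1\oplus W_\iota$ is irreducible, $\mathcal T$ has exactly one element $\tau$.
Frobenius reciprocity gives a nonzero map $\rho\to\tau_2$, which is an isomorphism.
\end{proof}

\begin{lemma}\label{gen}
The parameter of the element $\tau$ of $\mathcal T$ is a cuspidal representation of $\GL_4(\A)$.
\end{lemma}
\begin{proof}
Let $\phi=\bigoplus_i\sigma_i\boxtimes S_{d_i}$ be the parameter.
We use the standard $\gamma$-factors of the doubling method \cite{lr}.
The partial $L$-functions of $\tau$ and $\phi$ agree, so their functional equations give
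\begin{equation}\label{gam}
\prod_{v\in\{2,3,\infty\}}\gamma(s,\tau_v)=\prod_{v\in\{2,3,\infty\}}\ \prod_i\ \prod_{j=1}^{d_i}\gamma\bigl(s+\tfrac{d_i+1}{2}-j,\sigma_{i,v}\bigr).
\end{equation}
By multiplicativity, $\tau_3=\St\otimes\mu$ has the same $\gamma$-factor as the character $\mu$ of $H(\Q_3)$.
Up to a nowhere vanishing entire function, this factor is $L(\frac52-s,\mu)/L(s+\frac32,\mu)$.
It vanishes on an infinite arithmetic progression on the line $\myre s=-\frac32$.

The factors at $2$ in \eqref{gam} are rational functions of $2^{-s}$, and $\log2/\log3$ is irrational.
The zeros and poles of the factors at $\infty$ have bounded imaginary part.
So all these factors are finite and nonzero at almost all points of the progression.
Hence some factor at $3$ on the right of \eqref{gam} has a zero with real part $-\frac32$.

The zeros of $\gamma(s,\sigma_{i,3})$ are poles of $L(s,\sigma_{i,3})$.
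As $\sigma_{i,3}$ is unitary and generic, they satisfy $\myre s\geq-(n_i-1)/2$.
Thus $n_i+d_i\geq5$ for some $i$.
Since $n_id_i\leq4$, the pair $(n_i,d_i)$ is $(4,1)$ or $(1,4)$.
In the second case almost all $\tau_p$ are characters, and $\tau$ is one-dimensional by strong approximation.
This contradicts $\tau_3=\St\otimes\mu$.
\end{proof}

\begin{proposition}\label{class}
We have $\mathcal P=\{\pi^0,\pi^0\otimes\chi\}$, where $\pi^0$ has $e_2=5$ and $e_3=1$.
These two representations are distinct.
\end{proposition}
\begin{proof}
Let $\pi^0$ be the parameter of the element of $\mathcal T$.
By Lemma \ref{gen} and Theorem \ref{amf}, it is cuspidal and symplectic, so its central character is trivial.
It is unramified at $p\geq5$.
By Lemma \ref{tree} and the cases (a), (b) and (d) of Section \ref{MF},
\begin{itemize}
\item $\pi^0_\infty=\calD_{3/2}\oplus\calD_{1/2}$;
\item $\pi^0_3=\mu\boxtimes S_4$ with $\mu$ unramified;
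\item $\pi^0_2$ is a tame supercuspidal representation whose inertial characters have order $5$.
\end{itemize}
By Theorem \ref{jl} and \eqref{tame}, $\pi^0$ comes from a cohomological representation of $G(\A)$ with a nonzero $K_M$-fixed vector.
Hence $\pi^0$ and $\pi^0\otimes\chi$ belong to $\mathcal P$.
They differ at $3$.

Conversely, let $\pi\in\mathcal P$, twisted as in Lemma \ref{stein}.
It is symplectic by Lemma \ref{symp}.
By Theorem \ref{amf}, (a) and (b), there is an automorphic representation $\tau$ of $H(\A)$ with parameter $\pi$ which satisfies the first two conditions defining $\mathcal T$.

The parameter $\pi_2$ is irreducible, tame and symplectic, so $\tau_2$ is as in (b), (c) or (d).
In case (b) the character is unramified, and $\tau_2$ has an Iwahori-fixed vector.
In case (c) the Jacquet module of $\tau_2$ has a nonzero vector fixed by the intersection of $K(2)$ with the Levi subgroup.
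Jacquet's lemma then gives $\tau_2^{K(2)}\neq0$.
In case (d) the same conclusion is immediate.
Thus $\tau\in\mathcal T$, and $\pi=\pi^0$ by Lemma \ref{tree}.
\end{proof}

\subsection{Proofs of the main theorems}
Theorem \ref{volume} has already been proved.
We now deduce Theorems \ref{betti} and \ref{orb}.

Let $*\in\{M,N,Y\}$.
Since $K_*\supset K_M$, every infinite-dimensional $\pi'$ which contributes to \eqref{mats} corresponds to an element of $\mathcal P$.
By Lemma \ref{cusp}, such a $\pi'$ contributes only in degrees $2$ and $3$.
Hence $b_1=b_4=0$.

By Proposition \ref{class}, there are two such representations, each of multiplicity one.
They differ by the character $\chi\circ\Nrd$, which is trivial on $K_*$, so they contribute equally.
The space $X_*$ consists of two copies of $\Gamma_*\backslash\Hy$ by Lemma \ref{comp}.
Therefore
\begin{equation*}
b_2(\Gamma_*\backslash\Hy)=b_3(\Gamma_*\backslash\Hy)=\dim(\pi'_f)^{K_*},
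\end{equation*}
where $\pi'$ now denotes the representation corresponding to $\pi^0$.

At every $p\neq2$ the space of fixed vectors is a line.
The representation $\pi'_2$ has dimension $4$ and is trivial on $U_2$.
This gives $b_2(M)=4$.

The uniformizer $\varpi$ permutes the four eigenlines of $\F_{16}^\times$ cyclically, and $\varpi^4=2$ acts trivially.
So the fixed space of $\varpi^2$ has dimension $2$.
This gives $b_2(N)=2$.

Finally, the four characters of $\F_{16}^\times$ occurring in $\pi'_2$ have order $5$.
None of them is trivial on the subgroup of order $5$.
This gives $b_2(Y)=0$.
\qed

\end{document}
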